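\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\bg}{\bar\gamma}
\newcommand{\bz}{\bar\zeta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Prob}{\operatorname{Prob}}

\title{Compressed Sensing:\\ What are the Restricted Isometry Constants of a Gaussian Matrix?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many guarantees in compressed sensing are stated through the Restricted Isometry Property (RIP), whose constants record how much a matrix can stretch or shrink a sparse vector. To turn such a guarantee into a number of measurements one must know these constants. For Gaussian matrices whose dimensions grow in proportion to the sparsity, only bounds have been available.

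We prove that the lower and upper RIP constants converge, and we give both limits exactly, as variational problems over one nondecreasing function on $[0,1)$. At every undersampling and sparsity ratio the limits are strictly smaller than the bounds of Blanchard, Cartis and Tanner and the later bounds of Stojnic. We also give two-sided estimates in closed form, which match as the sparsity ratio tends to zero. As a consequence we locate the exact phase transition of the optimal RIP condition of order $2k$ for $\ell^1$-minimization. Under strong undersampling it asks for $1.97\ldots$ times as many measurements as the polytope analysis.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instrument reports $n$ linear combinations of $N>n$ unknown quantities. An adversary who knows the instrument prepares an input of unit length with only $k$ nonzero entries. How faint can the reading be made, and how loud? If the instrument is a matrix $A$ with independent $\mathcal N(0,1/n)$ entries and the $k$ positions are fixed beforehand, the answer is classical: the squared length of the reading ranges over roughly $[(1-\sqrt{k/n})^2,(1+\sqrt{k/n})^2]$, see \cite{Geman,Silverstein}. But the adversary may choose among $\binom Nk$ sets of positions, and these choices are strongly dependent.

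The answer matters in compressed sensing, where a sparse $x$ is to be recovered from $Ax$. Cand\`es and Tao \cite{CT} showed that efficient recovery is possible when no sparse vector is much distorted. We measure the distortion in the asymmetric way of Blanchard, Cartis and Tanner \cite{BCT}, and work in their asymptotic regime.

\begin{definition}[RIP Constants]
Let $T(k,N)$ be the set of unit vectors in $\RR^N$ with at most $k$ nonzero entries. For an $n\times N$ matrix $A$, put
\[
L(k,n,N;A):=1-\min_{x\in T(k,N)}\|Ax\|^2,\qquad U(k,n,N;A):=\max_{x\in T(k,N)}\|Ax\|^2-1 .
\]
\end{definition}

\begin{definition}[Proportional Growth]
Problem sizes $(k,n,N)$ grow proportionally, with parameters $(\delta,\rho)\in(0,1)^2$, if $n\to\infty$, $n/N\to\delta$ and $k/n\to\rho$.
\end{definition}

The main theorem of \cite{BCT} bounds $L$ and $U$ for Gaussian $A$ by explicit functions $\mathcal L(\delta,\rho)$ and $\mathcal U(\delta,\rho)$, found by a union bound over supports. Bah and Tanner \cite{BT} improved these by grouping overlapping supports. Stojnic \cite{St13} replaced the union bound by Gaussian comparison inequalities, and his are the best proven bounds known to us. Sakata and Kabashima \cite{SK} gave a nonrigorous replica estimate, which they did not expect to be exact. Lower bounds appear in \cite{LXG}, and sharp results are known when $k$ is fixed or grows slowly \cite{CJL,DJPY}. Under proportional growth we know of no earlier proof that $L$ or $U$ has a limit.

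This paper has three aims:
\begin{itemize}
\item to determine the limits of $L$ and $U$ at every $(\delta,\rho)\in(0,1)^2$;
\item to show that they are strictly below the bounds of \cite{BCT,St13} everywhere, and to estimate them in closed form;
\item to find exactly how much undersampling the RIP of order $2k$ can certify.
\end{itemize}

We treat $U$ and $L$ as ground state energies of spin glasses, and the closest earlier work lies in that field. Maximizing $\|Ax\|$ over the cube is the Hopfield model with Gaussian patterns, whose free energy was recently identified \cite{Ali,CCM}. Formulas have also been found for perceptrons and orthogonally invariant Ising models \cite{OAI}, and for nonconvex spherical and vector spin glasses \cite{CMsph,CHI}. Chen and Mourrat \cite{CMperc} explain why a bipartite model has a one-function variational formula as soon as one layer has a certain convexity. Our formula for $U$ is of that type. Stojnic \cite{St23} had earlier put forward multilevel characterizations of the maximum and the minimum over the cube. The present problem differs in its unbounded spins under a sparsity constraint, and in that $L$ is a min--max problem. We use none of these results, and give one argument for both constants from the classical tools in Panchenko's book \cite{Pan}.

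Section~\ref{sec:main} states and proves the results on $L$ and $U$. Section~\ref{sec:under} turns them into an undersampling theorem and closes with what remains open.

\section{Limits of RIP Constants for Gaussian Random Matrices}\label{sec:main}

A union bound uses one exponential moment. The exact answer uses a nested sequence of them. Throughout, $Z$ is a standard Gaussian variable or vector, $s:=\rho\delta$, and $\e\in\{+,-\}$ is a sign, identified with $\pm1$.

\begin{definition}[Profiles and Nested Averages]
A \emph{profile} is a nondecreasing step function $\g:[0,1)\to[0,\infty)$, say $\g=m_l$ on $[t_{l-1},t_l)$ with $0=t_0<\dots<t_r=1$. Write $\bg(t):=\int_t^1\g$. For $f:\RR^D\to\RR$ set $f_r:=f$ and
\begin{equation}\label{eq:rec}
f_{l-1}(x):=\frac1{m_l}\log\E\exp\Big(m_lf_l\big(x+\sqrt{t_l-t_{l-1}}\,Z\big)\Big),\qquad \cE_\g[f]:=f_0(0).
\end{equation}
A step with $m_l=0$ is a plain expectation. Refining the partition does not change $\cE_\g[f]$.
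\end{definition}

\begin{definition}[Asymptotic RIP Constants]
For $\delta,s\in(0,1)$ and a profile $\g$, let
\begin{align}
W(\g)&:=\inf_{a>\bg(0),\ \nu\in\RR}\Big\{\frac a2+\nu s+\cE_\g\Big[\Big(\frac{x^2}{2a}-\nu\Big)_+\Big]\Big\},\label{eq:W}\\
K_\e(\g)&:=\inf_bJ_\e(\g,b),\qquad J_\e(\g,b):=\frac b2+\frac\delta2\int_0^1\frac{dt}{b+\e\bg(t)},\label{eq:K}
\end{align}
where $b>0$ if $\e=+$ and $b>\bg(0)$ if $\e=-$. Optimizing over all profiles, define
\begin{equation}\label{eq:S}
S_+:=\inf_\g\{K_+(\g)+W(\g)\},\qquad S_-:=\sup_\g\{K_-(\g)-W(\g)\},
\end{equation}
and
\[
L^*(\delta,\rho):=1-S_-^2/\delta,\qquad U^*(\delta,\rho):=S_+^2/\delta-1 .
\]
\end{definition}

\begin{theorem}[Exact RIP Constants]\label{thm:main}
Let $(k,n,N)$ grow proportionally and let $A$ have independent $\mathcal N(0,1/n)$ entries. For every $\eta>0$,
\[
\Prob\big(|L(k,n,N;A)-L^*(\delta,\rho)|<\eta\ \text{ and }\ |U(k,n,N;A)-U^*(\delta,\rho)|<\eta\big)\to1
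\]
exponentially in $n$.
\end{theorem}

\begin{remark}\label{rem:special}
Each profile gives a valid bound that involves only one-dimensional integrals. Let $z_s$ solve $\Prob(|Z|>z_s)=s$, and put $w(s)^2:=\E[Z^2;|Z|>z_s]$. The profile $\g=0$ gives $\sqrt\delta\pm w(s)$, the bounds that follow from Gordon's inequalities \cite{Gordon}. Constant profiles give the lifted bounds of Stojnic \cite{St13}, the constant being his parameter $c_3^{(s)}$.
\end{remark}

The limits can be trapped between elementary expressions. Write $y(\lambda):=\lambda-1-\log\lambda$ and $H(s):=-s\log s-(1-s)\log(1-s)$.

\begin{theorem}[Closed-Form Estimates]\label{thm:closed}
We have $0<L^*<1$ and $U^*>0$. Both $\lambda=1-L^*(\delta,\rho)$ and $\lambda=1+U^*(\delta,\rho)$ satisfy
\begin{equation}\label{eq:closed}
\frac{w(\rho\delta)^2}{\delta}\ \le\ y(\lambda)\ \le\ \frac{2H(\rho\delta)}{\delta}+\rho+\rho\log\Big(1+\frac{(\lambda-1)^2}{\rho\lambda}\Big).
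\end{equation}
As $\rho\to0$, uniformly in $\delta\in(0,1)$,
\begin{equation}\label{eq:asym}
y(\lambda)=(2+o(1))\,\rho\log\frac1{\rho\delta}.
\end{equation}
\end{theorem}

Thus for fixed $\delta$ both limits are asymptotic to $2\sqrt{\rho\log(1/\rho)}$. The bounds of \cite{BCT} have $\sqrt6$ in place of $2$; compare \cite{BT2}. The next result shows that there is a gap at every point of the phase space, for \cite{BCT} and, by Remark~\ref{rem:special}, for \cite{St13}.

\begin{theorem}[Strict Improvement]\label{thm:strict}
For every $(\delta,\rho)\in(0,1)^2$, neither optimum in \eqref{eq:S} is attained by a profile. Moreover $L^*(\delta,\rho)<\mathcal L(\delta,\rho)$ and $U^*(\delta,\rho)<\mathcal U(\delta,\rho)$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

Let $G=\sqrt nA$, and put
\[
\sigma_+:=N^{-1/2}\max_{x\in T(k,N)}\|Gx\|,\qquad \sigma_-:=N^{-1/2}\min_{x\in T(k,N)}\|Gx\| .
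\]
Both are $N^{-1/2}$-Lipschitz functions of $G$, so
\begin{equation}\label{eq:conc}
\Prob(|\sigma_\e-\E\sigma_\e|>\eta)\le2e^{-N\eta^2/2}.
\end{equation}
It therefore suffices to prove $\E\sigma_\e\to S_\e$. We first study the functionals and then collect the probabilistic tools. Proposition~\ref{prop:bound} shows that each profile gives a bound, and Proposition~\ref{prop:sharp} shows that these bounds leave no gap. Until the last step we assume only that $n/N\to\delta$ and $k/N\to s$ with $\delta,s\in(0,1)$.

\subsubsection{The Functionals}

The \emph{tilted chain} of $(\g,f)$ starts at $X_0=0$. Given $X_{t_{l-1}}=x$, the point $X_{t_l}$ has density $\exp(m_l(f_l(\cdot)-f_{l-1}(x)))$ with respect to $\mathcal N(x,(t_l-t_{l-1})I)$. If $f$ depends on a parameter, differentiating \eqref{eq:rec} gives $\partial\cE_\g[f]=\E\,\partial f(X_1)$.

\begin{lemma}\label{lem:E}
(a) $\cE_\g$ is monotone, commutes with adding constants, and is additive over functions of disjoint sets of coordinates. For $c>0$, $\cE_\g[cf]=c\,\cE_{c\g}[f]$.

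(b) If $f$ is $C$-Lipschitz, then $|\cE_\g[f]-\cE_g[f]|\le\frac12C^2\int_0^1|\g-g|$ for all profiles $\g,g$.

(c) Let $\theta\in\RR$ with $\theta\bg(0)<1$. Then
\[
\cE_\g[\theta x^2/2]=\frac\theta2\int_0^1\frac{dt}{1-\theta\bg(t)} .
\]
For the tilted chain of $\theta x^2/2$, the variables $X_{t_l}/(1-\theta\bg(t_l))$ have independent centered Gaussian increments and variance $\int_0^{t_l}(1-\theta\bg)^{-2}$.
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), use a common partition. Each $f_l$ is $C$-Lipschitz. The derivative of one step of \eqref{eq:rec} in $m=m_l$ is $\operatorname{Ent}(e^{mf_l})/(m^2\E e^{mf_l})$. By the Gaussian logarithmic Sobolev inequality it lies in $[0,C^2(t_l-t_{l-1})/2]$.

For (c), let $c_l=1-\theta\bg(t_l)$. Backward induction gives $f_l(x)=\theta x^2/(2c_l)+\frac\theta2\int_{t_l}^1(1-\theta\bg)^{-1}$. The tilted transition from $x$ is Gaussian with mean $xc_l/c_{l-1}$ and variance $(t_l-t_{l-1})c_l/c_{l-1}$. Finally, $(t_l-t_{l-1})/(c_{l-1}c_l)=\int_{t_{l-1}}^{t_l}(1-\theta\bg)^{-2}$.
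\end{proof}

For $h\in\RR^N$ let $\|h\|_{(k)}:=\max_{x\in T(k,N)}h\cdot x$, the Euclidean norm of the $k$ entries of largest magnitude. Put
\[
W_{k,N}(\g):=N^{-1}\cE_\g\big[\sqrt N\|\cdot\|_{(k)}\big].
\]
By Lemma~\ref{lem:E}(b), $W_{k,N}$ is $\frac12$-Lipschitz for the $L^1$ distance.

\begin{lemma}\label{lem:W}
The infimum in \eqref{eq:W} is attained, at a pair with $\nu>0$. With $x_0=\sqrt{2a\nu}$, the tilted chain of $\phi(x)=(x^2/(2a)-\nu)_+$ satisfies
\begin{equation}\label{eq:stat}
\Prob(|X_1|>x_0)=s,\qquad \E[X_1^2;|X_1|>x_0]=a^2 .
\end{equation}
As $N\to\infty$ with $k/N\to s$, $W_{k,N}\to W$ uniformly on $\{\g\le B\}$ for each $B$. Also $W(0)=w(s)$.
\end{lemma}

\begin{proof}
Let $Q(a)=\frac12\int_0^1(a-\bg)^{-1}$. By Lemma~\ref{lem:E}, the objective in \eqref{eq:W} is finite and is at least
\[
a/2+\nu s+(Q(a)-\nu)_+\ \ge\ a/2+\max\{sQ(a),\,s\nu,\,-(1-s)\nu\}.
\]
Since $\bg(0)-\bg(t)\le m_rt$, we have $Q(a)\to\infty$ as $a\downarrow\bg(0)$. So there is an interior minimizer. We may differentiate under the expectations, dominating by a quadratic with slightly smaller $a$. This gives $\Prob(X_1^2>2a\nu)=s$, which forces $\nu>0$, and then \eqref{eq:stat}. In particular $\E\phi(X_1)=a/2-\nu s$, and for $\g=0$ we get $W(0)=a=w(s)$.

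Let $F=\sqrt N\|\cdot\|_{(k)}$ and $\Phi(h)=\sum_i\phi(h_i)$. Apply $h_iv_i\le av_i^2/2+\nu+\phi(h_i)$ on the support of $v\in\sqrt N\,T(k,N)$. This gives $F\le Na/2+k\nu+\Phi$, so $\limsup W_{k,N}(\g)\le W(\g)$.

Conversely, the tilted chain $\mathbf X$ of $\Phi$ consists of $N$ independent copies of $X$. By \eqref{eq:rec} and Jensen's inequality,
\[
(F_{l-1}-\Phi_{l-1})(\mathbf X_{t_{l-1}})=\frac1{m_l}\log\E\big[e^{m_l(F_l-\Phi_l)(\mathbf X_{t_l})}\mid\mathbf X_{t_{l-1}}\big]\ge\E\big[(F_l-\Phi_l)(\mathbf X_{t_l})\mid\mathbf X_{t_{l-1}}\big],
\]
with equality of the outer terms if $m_l=0$. Hence $\cE_\g[F]-\cE_\g[\Phi]\ge\E(F-\Phi)(\mathbf X_1)$. By \eqref{eq:stat} and the law of large numbers, $F(\mathbf X_1)/N\to a$. Fatou's lemma gives
\[
\liminf W_{k,N}(\g)\ge\cE_\g[\phi]+a-(a/2-\nu s)=W(\g).
\]
Uniformity follows from the Lipschitz bound, because $\{\g\le B\}$ is totally bounded in $L^1$.
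\end{proof}

The function $J_\e(\g,\cdot)$ is convex and tends to infinity at both ends of its domain. Its minimizer is characterized by
\begin{equation}\label{eq:bstat}
\delta\int_0^1(b+\e\bg(t))^{-2}\,dt=1 .
\end{equation}
The next inequality links the two signs and is the reason one argument handles both RIP constants. It plays the part of the convexity of the spherical layer in \cite{CMsph,Ali}; the integrals in \eqref{eq:K} are of Crisanti--Sommers type \cite{CS}. Put
\[
\Lambda(\g,g):=\int_0^1\!\!\int_0^1\max\{\g(t),g(t')\}\,dt\,dt' .
\]

\begin{lemma}\label{lem:dual}
Let $\g,g$ be strictly positive profiles, $\chi>0$, and $b=\bar g(0)+\delta/(\chi+\bg(0))$. Then
\[
J_-(g,b)\le J_+(\g,\chi)+\tfrac12\Lambda(\g,g).
\]
\end{lemma}

\begin{proof}
Let $m_1<\dots<m_r$ be the values taken by $\g$ or $g$. Let $p_l$ and $q_l$ be the lengths of $\{\g=m_l\}$ and $\{g=m_l\}$. Put $P_l=\chi+\sum_{j>l}m_jp_j$ and $Q_l=b-\sum_{j>l}m_jq_j$, so that $P_0Q_0=\delta$. Integrate, sum by parts with $1/m_{r+1}:=0$, and use $\log v\le v-1$:
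\begin{align*}
\delta\int_0^1\Big(\frac1{b-\bar g}-\frac1{\chi+\bg}\Big)
&=\sum_l\frac\delta{m_l}\log\frac{P_lQ_l}{P_{l-1}Q_{l-1}}
=\sum_l\Big(\frac1{m_l}-\frac1{m_{l+1}}\Big)\delta\log\frac{P_lQ_l}\delta\\
&\le\sum_l\Big(\frac1{m_l}-\frac1{m_{l+1}}\Big)(P_lQ_l-\delta)
=\sum_l\frac{P_lQ_l-P_{l-1}Q_{l-1}}{m_l}.
\end{align*}
The last sum is
\[
\sum_l(q_lP_l-p_lQ_{l-1})=\chi-b+\sum_{j>l}m_jp_jq_l+\sum_{j\ge l}m_jq_jp_l=\chi-b+\Lambda(\g,g).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:const}
For a constant profile $m>0$ and any $a>m$,
\begin{align}
W(m)&\le\frac a2+\frac1{2m}\Big(2H(s)+s\log\frac a{a-m}\Big),\label{eq:Wm}\\
K_\e(m)&=\frac b2-\frac{\e\delta}{2m}\log\frac{b^2}\delta,\quad\text{where }b>0\text{ solves }b(b+\e m)=\delta,\label{eq:Km}\\
\frac m2+\e K_\e(m)&=\max_{\sigma>0}\Big\{\e\sigma-\frac\delta{2m}\,y(\sigma^2/\delta)\Big\}.\label{eq:Km2}
\end{align}
The maximum is attained where $\e(\sigma-\delta/\sigma)=m$. If $s<\delta$, then $S_->0$.
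\end{lemma}

\begin{proof}
We have $\E\exp(m(Z^2/(2a)-\nu)_+)\le1+e^{-m\nu}(1-m/a)^{-1/2}$. Choosing $\nu$ so that the last term is $s/(1-s)$ gives \eqref{eq:Wm}. Formula \eqref{eq:Km} follows from \eqref{eq:bstat}. The function in \eqref{eq:Km2} is concave and is stationary at $\sigma=\delta/b$, where \eqref{eq:Km} gives its value. Finally, take $\e=-$ and $a=b$. Then $2m(K_-(m)-W(m))\ge(\delta-s)\log(b^2/\delta)-2H(s)$, which is positive for large $m$ because $b>m$.
\end{proof}

\subsubsection{Tools from Spin Glass Theory}

Brackets $\la\cdot\ra$ denote an average over independent samples $x^1,x^2,\dots$ from a random probability measure. For unit vectors, $R_{ij}:=x^i\cdot x^j$ is their \emph{overlap}. An array $(R_{ij})$ satisfies the \emph{Ghirlanda--Guerra (GG) identities} if
\begin{equation}\label{eq:GG}
\ell\,\E\la FR_{1,\ell+1}^p\ra=\E\la F\ra\,\E\la R_{12}^p\ra+\sum_{i=2}^\ell\E\la FR_{1i}^p\ra
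\end{equation}
for all $p\ge1$, $\ell\ge2$ and all monomials $F$ in $(R_{ij})_{i,j\le\ell}$.

Call a profile $\zeta$ \emph{admissible} if its values satisfy $0<m_1<\dots<m_r<1$. Setting $\zeta(1)=1$ makes it a distribution function on $[0,1]$, and every distribution function on $[0,1]$ is a weak limit of admissible ones. The \emph{Ruelle cascade} of $\zeta$ lives on the tree with leaves $\xi\in\NN^r$. The children of each vertex of depth $l-1$ carry the points of an independent Poisson process of intensity $v^{-1-m_l}dv$ on $(0,\infty)$. The weight $\pi_\xi$ is the product of the points along the path to $\xi$. One has $\E|\log\sum\pi_\xi|<\infty$, and $v_\xi$ denotes the normalized weight.

The \emph{cascade field} is $h_\xi=\sum_l\sqrt{t_l-t_{l-1}}\,Z_{\xi|l}\in\RR^D$, with independent standard Gaussian vectors at the vertices. Each coordinate has covariance $\tau(\xi,\xi'):=t_l$, where $l$ is the depth of the last common ancestor. We use two known facts.

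\begin{itemize}
\item[(F1)] \emph{Invariance} \cite[Chapter 2]{Pan}, \cite{PT}. Suppose $\cE_\zeta[f]$ is finite. After a relabeling that preserves the tree, the weights $\pi_\xi\exp(f(h_\xi)-\cE_\zeta[f])$ have the law of $(\pi_\xi)$. Independently of these weights, the partial sums of the $h_\xi$ form a tree-indexed Markov chain with the tilted transitions. In particular, $\log\sum_\xi v_\xi e^{f(h_\xi)}$ has mean $\cE_\zeta[f]$ and mean absolute deviation at most $2\E|\log\sum\pi_\xi|$.

\item[(F2)] \emph{Uniqueness} \cite[Chapter 2]{Pan}, which combines Panchenko's ultrametricity theorem \cite{PanU} with Talagrand's positivity principle. For samples $\xi^i$ from $(v_\xi)$, the array $\tau(\xi^i,\xi^j)$ satisfies \eqref{eq:GG}, and $\tau(\xi^1,\xi^2)$ has distribution function $\zeta$. Conversely, let $(R_{ij})$ be a positive semidefinite array with unit diagonal, whose law is invariant under permuting the indices and satisfies \eqref{eq:GG}. Then $R_{12}\ge0$ almost surely, and the law of the array is determined by the distribution function $\zeta$ of $R_{12}$.
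\end{itemize}

We call the latter \emph{the GG array of $\zeta$}, and write $\bz(t)=\int_t^1\zeta$. The notation $\tilde\zeta\to\zeta$ means that admissible $\tilde\zeta$ converge weakly to $\zeta$. By compactness and (F2), the cascade arrays of $\tilde\zeta$ then converge in law to the GG array of $\zeta$.

The next two lemmas are standard \cite[Chapters 1 and 3]{Pan}; we prove them in the form needed. Let $\Sigma_N$ be a finite set of unit vectors. Let $g_p$, $p\ge1$, be independent centered Gaussian processes on $\Sigma_N$ with covariance $(x\cdot x')^p$. For $\omega\in[0,3]^\NN$ put
\[
P_\omega(x):=N^{1/3}\sum_{p\ge1}2^{-p}\omega_pg_p(x).
\]
Let $\E_\omega$ be the average over independent $\omega_p$ uniform on $[1,2]$.

\begin{lemma}\label{lem:GG}
Let $\mathcal H_N$ be a random function on $\Sigma_N$, independent of the $g_p$. Consider the measure proportional to $e^{\mathcal H_N+P_\omega}$, with normalizing sum $\mathcal Z$. Assume $\sup_\omega\E|\log\mathcal Z-\E\log\mathcal Z|=O(\sqrt N)$. Let $D_N(\omega)$ be measurable, with $D_N\ge-C$ and $\E_\omega D_N\le C$. Then there are $\omega_N$ such that $D_N(\omega_N)\le\E_\omega D_N+o(1)$ and every limit in law of the overlap array satisfies \eqref{eq:GG}.
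\end{lemma}

\begin{proof}
Fix $p$, let $c=N^{1/3}2^{-p}$, and view $\varphi=\log\mathcal Z$ as a convex function of $\omega_p$. Gaussian integration by parts gives $\E\varphi'=c\,\E\la g_p\ra=c^2\omega_p(1-\E\la R_{12}^p\ra)\in[0,6c^2]$. Integrating $\E\varphi''$ gives $\E_\omega\E\la(g_p-\la g_p\ra)^2\ra\le6$. Comparing $\varphi'$ with difference quotients of step $\eta\le1$ gives
\[
\E_\omega\E|\varphi'-\E\varphi'|\le12c^2\eta+O(\sqrt N/\eta).
\]
With $\eta=N^{1/4}/c$ we obtain $\E_\omega\E\la|g_p-\E\la g_p\ra|\ra=O(N^{1/4})$. By another integration by parts, $|\E\la Fg_p(x^1)\ra-\E\la F\ra\E\la g_p\ra|$ is $c\omega_p$ times the absolute error in \eqref{eq:GG}. So that error tends to $0$ on average over $\omega$.

Add the countably many errors with rapidly decreasing positive weights to get $\Delta_N(\omega)$, with $\E_\omega\Delta_N\le\eta_N^2$ for some positive $\eta_N\to0$. Choose $\omega_N$ at which $D_N+\Delta_N/\eta_N\le\E_\omega D_N+\eta_N$. Then $\Delta_N(\omega_N)\to0$.
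\end{proof}

\begin{lemma}\label{lem:cont}
Consider a sequence of random discrete probability measures and random covariance kernels $C(x,x')$ for which the array $C_{ij}=C(x^i,x^j)$ converges in law. Given these, let $z(x)\in\RR^D$ have independent centered Gaussian coordinates with covariance $C$. For bounded continuous $u$ and $F$, the quantities
\[
\E\log\la e^{u(z)}\ra\qquad\text{and}\qquad
\E\frac{\big\la F\big((C_{ij})_{i,j\le\ell},(z(x^i))_{i\le\ell}\big)\prod_{i\le\ell}e^{u(z(x^i))}\big\ra}{\la e^{u(z)}\ra^\ell}
\]
converge, to limits that depend only on the limiting law of the array. If $C(x,x)=1$, the assertion about the first quantity also holds for continuous $u\le0$ of at most quadratic growth.
\end{lemma}

\begin{proof}
Approximate $\log v$ and $v^{-\ell}$ uniformly by polynomials on an interval containing the range of $e^u$. After integrating out $z$, each term is the expectation of a bounded continuous function of finitely many $C_{ij}$. For the last claim, do the same with $\log\max\{v,e^{-B}\}$ on $[0,1]$. By Jensen's inequality this truncation costs at most $\E(\la|u(z)|\ra-B)_+\le\E u(Z)^2/B$.
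\end{proof}

For $\beta\ge1$, a \emph{$\beta$-grid} of $T(k,N)$ is a union, over all supports of size $k$, of $(1/\beta)$-nets of the corresponding unit spheres. It can be chosen with at most $(6\beta)^N$ points, and we always do so.

\subsubsection{Every Profile Gives a Bound}

We interpolate between the matrix and a cascade field, in the manner of Guerra \cite{Guerra}. Rows are added in a Poisson number of blocks, as clauses are in \cite{FL03}. The monotone coupling of two overlaps is also central to Mourrat's bound for bipartite models \cite{Mourrat}.

\begin{proposition}\label{prop:bound}
For every profile $\g$ and both signs, $\limsup\e\,\E\sigma_\e\le W(\g)+\e K_\e(\g)$.
\end{proposition}

\begin{proof}
Adding a constant $\eta>0$ to $\g$ raises $W$ by at most $\eta/2$ and does not raise $\e K_\e$. So assume $\g>0$. Pass to a subsequence along which $\E\sigma_\e\to\sigma$. Fix $b_0>0$, an integer $D$, and $\beta>1+\max\g$, and define on $\RR^D$
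\[
u(z):=\frac1{2b_0}\min\big\{0,\ \e(\|z\|^2-D\sigma^2/\delta)\big\}.
\]
Let $G_1,G_2,\dots$ be independent standard Gaussian $D\times N$ matrices, the first $I=\lfloor n/D\rfloor$ of which are row blocks of $G$. Let $\Sigma$ be a $\beta$-grid of $T(k,N)$. Take the cascade of $\g/\beta$ with its field $h_\xi\in\RR^N$, and a Poisson variable $I_t$ of mean $tI$, all independent. For $t\in[0,1]$ put
\[
\varphi(t):=\E\log\sum_\xi v_\xi\sum_{x\in\Sigma}\exp\Big(\beta\sum_{i\le I_t}u(G_ix)+\beta\sqrt{(1-t)N}\,h_\xi\cdot x+P_\omega(x)\Big).
\]
By Jensen's inequality, one more block changes the expected logarithm by at most $\beta\,\E|u(Z)|$.

\emph{The endpoints.} By (F1), Lemma~\ref{lem:E}(a), and Jensen's inequality for $P_\omega$,
\begin{equation}\label{eq:end0}
\varphi(0)\le\beta NW_{k,N}(\g)+N\log(6\beta)+O(N^{2/3}).
\end{equation}
Let $x^*$ attain $\sigma_\e$, chosen as a function of $G^TG$. By invariance of $G$ under left rotations, $Gx^*$ has a uniform direction independent of its length $\sigma_\e\sqrt N$. Hence
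\[
\limsup\E|u(G_ix^*)|\le\frac{\sigma^2}{2b_0\delta}\,\E\big|\|Z\|^2-D\big|\le\frac{\sigma^2\sqrt{2D}}{2b_0\delta}.
\]
Moving $x^*$ to the grid changes $\sum_{i\le I}u(G_ix^*)$ by at most $\|G\|^2/(b_0\beta)$. Replacing $I_1$ by $I$ costs $O(\sqrt N)$. So, with $C$ independent of $\beta$ and $D$,
\begin{equation}\label{eq:end1}
\varphi(1)\ge-C\beta N(D^{-1/2}+\beta^{-1})-o(N).
\end{equation}

\emph{The derivative.} Let $z(x)$ be a fresh block applied to $x$. Poisson differentiation and Gaussian integration by parts give
\begin{equation}\label{eq:der}
\varphi'(t)=I\,\E\log\la e^{\beta u(z(x))}\ra-\frac{\beta^2N}2\,\E\la1-\tau(\xi^1,\xi^2)R_{12}\ra .
\end{equation}
In particular $\varphi'/N$ is bounded uniformly in $t$, $\omega$ and $N$.

Fix $t\in(0,1)$. We check the hypothesis of Lemma~\ref{lem:GG} for the marginal law of $x$. The normalizing sum has the form $\sum v_\xi e^{f(h_\xi)}$, where $f$ is independent of the cascade. By (F1) its logarithm is within $O(1)$ of $\cE_{\g/\beta}[f]$ in mean. The gradient of $\cE_{\g/\beta}[f]$ in the remaining Gaussian variables is an average of gradients of the exponent. Its norm is thus at most $O(N^{1/3})$ plus $\beta/b_0$ times the operator norm of the stacked blocks. Given $I_t$, the Poincar\'e inequality bounds the variance by $O(N+I_t)$. The conditional mean is Lipschitz in $I_t$, so the total fluctuation is $O(\sqrt N)$.

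Apply Lemma~\ref{lem:GG} with $D_N=-\varphi'(t)/N$, along a subsequence realizing $\limsup\E_\omega\varphi'(t)/N$. Along a further subsequence, $(R_{ij})$ converges to the GG array of some $\zeta$, and $(\tau,R_{12})$ converges in law. By (F1) and (F2), $\tau$ has distribution function $\g/\beta$. In the limit, therefore,
\[
\E[\tau R_{12}]=\int_0^1\!\!\int_0^1\Prob(\tau>v,\ R_{12}>v')\,dv\,dv'\le1-\beta^{-1}\Lambda(\g,\beta\zeta),
\]
since the probability of an intersection is at most the smaller of the two probabilities. By Lemma~\ref{lem:cont} and (F1), the first expectation in \eqref{eq:der} tends to $\lim_{\tilde\zeta\to\zeta}\beta\,\cE_{\beta\tilde\zeta}[u]$. Thus
\[
\limsup\frac{\E_\omega\varphi'(t)}{\beta N}\le\Xi:=\sup_{g>0}\Big\{\frac\delta D\,\cE_g[u]-\frac12\Lambda(\g,g)\Big\},
\]
the supremum being over strictly positive profiles. Integrate over $t$, using Fatou's lemma, and combine with \eqref{eq:end0} and \eqref{eq:end1}:
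\begin{equation}\label{eq:interp}
-C(D^{-1/2}+\beta^{-1})\le W(\g)+\beta^{-1}\log(6\beta)+\Xi .
\end{equation}

\emph{Bounding $\Xi$.} For every $b\ge b_0$ we have $u(z)\le\e(\|z\|^2-D\sigma^2/\delta)/(2b)$. If also $b>\e\bar g(0)$, Lemma~\ref{lem:E} gives
\[
\frac\delta D\,\cE_g[u]\le\e\Big(J_{-\e}(g,b)-\frac b2-\frac{\sigma^2}{2b}\Big).
\]
For $\e=+$, let $\chi$ minimize $J_+(\g,\cdot)$, and take $b_0=\delta/(\chi+\bg(0))$ and $b=b_0+\bar g(0)$. Lemma~\ref{lem:dual} and $b/2+\sigma^2/(2b)\ge\sigma$ give $\Xi\le K_+(\g)-\sigma$.

For $\e=-$, take $b=b_0$. Lemma~\ref{lem:dual}, with $\g$ and $g$ exchanged, gives $J_+(g,b_0)+\frac12\Lambda(\g,g)\ge K_-(\g)$. Hence $\Xi\le b_0/2+\sigma^2/(2b_0)-K_-(\g)$.

Now let $\beta,D\to\infty$ in \eqref{eq:interp}. In the second case, finish by letting $b_0\downarrow\sigma$.
\end{proof}

\subsubsection{The Bounds Leave No Gap}

We use the cavity scheme of Aizenman, Sims and Starr \cite{ASS}, adding coordinates in large blocks as Chen did for spherical models \cite{WKChen}. The first step computes the effect of new rows. It also shows that the inner products of the images $Gx^i$ are functions of the overlaps.

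\begin{lemma}\label{lem:rows}
Fix $\theta\ne0$ and an integer $d\ge2$. Let $G$ be standard Gaussian of size $n\times N$ with $n/N\to\alpha>0$. Let $\la\cdot\ra$ and $\mathcal Z$ belong to the weights $\exp(\frac\theta2\|Gx\|^2+P_{\omega_N}(x))$ on $\Sigma_N$, and suppose the overlaps converge in law to the GG array of $\zeta$. Append $d$ independent rows to get $G'$, $\la\cdot\ra'$ and $\mathcal Z'$. Then $\theta\bz(0)<1$ and
\begin{equation}\label{eq:rows}
\E\log\frac{\mathcal Z'}{\mathcal Z}\to\frac{d\theta}2\int_0^1\frac{dt}{1-\theta\bz(t)} .
\end{equation}
Under $\E\la\cdot\ra'$ the array $(G'x^i\cdot G'x^j/N)$, including its diagonal, converges in law to $(\alpha V_\theta(R_{ij}))$. Here $(R_{ij})$ is the GG array of $\zeta$ and $V_\theta(t):=\int_0^{t_+}(1-\theta\bz)^{-2}$.
\end{lemma}

\begin{proof}
Let $z(x)\in\RR^d$ be the new rows applied to $x$. For $\vartheta$ between $0$ and $\theta$, let $\la\cdot\ra_\vartheta$ be $\la\cdot\ra$ reweighted by $e^{\vartheta\|z\|^2/2}$. For each $p>0$,
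\begin{equation}\label{eq:mom}
\sup_{N,\vartheta}\E\la\|z\|^p\ra_\vartheta<\infty .
\end{equation}
Indeed, $\la\|z\|^p\ra_\vartheta$ is nondecreasing in $\vartheta$, so only the endpoints matter. The case $\vartheta=0$ is clear. At $\vartheta=\theta$ the measure depends on $G'$ only through $G'^TG'$. So $G'x$ has a uniform direction independent of its length, which is at most $\|G'\|$. This gives \eqref{eq:mom}.

Suppose $\vartheta\bz(0)<1$. We claim that under $\E\la\cdot\ra_\vartheta$ the overlaps and the vectors $z(x^i)$ converge jointly in law. In the limit, $(R_{ij})$ is the GG array of $\zeta$, and given this array the $d$ coordinates are independent centered Gaussian sequences with covariance $V_\vartheta(R_{ij})$.

For the cascade of $\tilde\zeta$, with $z=h_\xi$, this description is exact with $\tilde\zeta$ in place of $\zeta$, by (F1) and Lemma~\ref{lem:E}(c). It converges to the claimed law as $\tilde\zeta\to\zeta$. If $\|z\|^2$ is replaced by $\min\{\|z\|^2,B\}$ in the weight, Lemma~\ref{lem:cont} shows that our measures and the cascades have the same limits. The replacement moves the measure in total variation by at most $\la\mathbf 1(\|z\|^2>B)\ra_{\max\{\vartheta,0\}}$. This has expectation $O(1/B)$, by \eqref{eq:mom} for our measures and by the exact description for the cascades. Letting $B\to\infty$ proves the claim. By \eqref{eq:mom}, moments converge as well.

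In particular $\E\la\|z\|^2\ra_\vartheta\to dV_\vartheta(1)$. If $\theta\bz(0)\ge1$, let $\vartheta\uparrow1/\bz(0)$. Since $\bz(0)-\bz(t)\le t$, we get $V_\vartheta(1)\to\infty$, contradicting \eqref{eq:mom}. So $\theta\bz(0)<1$. Now \eqref{eq:rows} follows by dominated convergence from
\[
\E\log(\mathcal Z'/\mathcal Z)=\frac12\int_0^\theta\E\la\|z\|^2\ra_\vartheta\,d\vartheta .
\]
Finally, the rows of $G'$ are exchangeable under $\E\la\cdot\ra'$. For any $i,j$, equal or not, the claim gives
\[
\E\Big\la\Big(\frac{G'x^i\cdot G'x^j}{n+d}-V_\theta(R_{ij})\Big)^2\Big\ra'
=\E\Big\la\prod_{\mu=1}^2\big(z_\mu(x^i)z_\mu(x^j)-V_\theta(R_{ij})\big)\Big\ra'+O(1/n)\to0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sharp}
$\liminf\E\sigma_+^2\ge S_+^2$ and $\limsup\E\sigma_-^2\le\max\{S_-,0\}^2$.
\end{proposition}

\begin{proof}
Both $S_\pm$ are finite, by Proposition~\ref{prop:bound}. Fix the sign $\e$, a large $\beta$, and a large integer $M$, and put $\theta=\e\beta$. Let $\kappa=\lceil sM\rceil-1$. Choose an integer $d$ with $0<\e(\delta M-d)\le1$, and put $\alpha=d/M<1$.

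Let $\Sigma$ be a $\beta$-grid of $T(\kappa,M)$ and $\Sigma^{(q)}=q^{-1/2}\Sigma^q\subset T(q\kappa,qM)$. Let $G_q$ be standard Gaussian of size $qd\times qM$, and put
\[
E_*:=\liminf_{q\to\infty}\frac1{qM}\,\E\max_{x\in\Sigma^{(q)}}\e\|G_qx\|^2 .
\]
In the original problem take $q=\lfloor N/M\rfloor$. For large $N$ we have $q\kappa\le k$ and $\e(n-qd)\ge0$. Hence
\begin{equation}\label{eq:sub}
\liminf\e\,\E\sigma_\e^2\ge E_* .
\end{equation}
From now on $N=qM$. Let $F_q(\omega)=\E\log\sum_{x\in\Sigma^{(q)}}\exp(\frac\theta2\|G_qx\|^2+P_\omega(x))$. Then
\begin{equation}\label{eq:ass}
\liminf_q\frac{\E_\omega(F_{q+1}-F_q)}{\beta M}\le\liminf_q\frac{\E_\omega F_q}{\beta Mq}\le\frac{E_*}2+\frac{\log(6\beta)}\beta .
\end{equation}

\emph{Splitting the increment.} Write a point of $\Sigma^{(q+1)}$ as $\hat x=(\sqrt q\,x,x'')/\sqrt{q+1}$, with $x\in\Sigma^{(q)}$ and $x''\in\Sigma$. The perturbations at $\hat x$ in $F_{q+1}$ and at $x$ in $F_q$ have covariances that differ by $O(N^{-1/3})$. By Gaussian interpolation, replacing the first by the second changes $F_{q+1}$ by $o(1)$, uniformly in $\omega$. The increment is then the effect of appending $d$ rows, which gives $G'$, plus the effect of appending $M$ columns $G''$. Both effects are bounded below uniformly in $q$ and $\omega$, by Jensen's inequality.

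The Poincar\'e inequality shows that the logarithm in $F_q$ has variance $O(N)$. So Lemma~\ref{lem:GG} applies to $F_{q+1}-F_q$, along a subsequence realizing the left side of \eqref{eq:ass}. Fix the resulting $\omega_N$, and pass to a subsequence along which the overlaps converge to the GG array of some $\zeta$. The effect of the rows is given by \eqref{eq:rows}. Lemma~\ref{lem:rows} also gives $\E\la|\|G'x\|^2/N-e|\ra'\to0$, where
\[
0<e:=\alpha V_\theta(1)\le(1+\sqrt\alpha)^2<4 .
\]

\emph{The columns.} Put $h(x)=G''^TG'x/\sqrt N\in\RR^M$. Given $G'$, its coordinates are independent and Gaussian with covariance $G'x\cdot G'x'/N$. Expanding the square,
\begin{align*}
\|G_{q+1}\hat x\|^2&=\frac{q\|G'x\|^2+2q\sqrt M\,h(x)\cdot x''+\|G''x''\|^2}{q+1}\\
&=\|G'x\|^2+2\sqrt M\,h(x)\cdot x''+M(\alpha-e)+\mathrm{err},
\end{align*}
where $\E\la\max_{x''}|\mathrm{err}|\ra'\to0$. The grid satisfies $\max_{x''\in\Sigma}\e h\cdot x''\ge c\|h\|_{(\kappa)}$ with $c=1-1/(2\beta^2)$. Let $f=c\beta\sqrt M\|\cdot\|_{(\kappa)}$. Keep only the best $x''$, truncate $f$ at a level $B$, and remove the error term by Jensen's inequality. The effect of the columns is then at least
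\[
\frac{\theta M}2(\alpha-e)+\E\log\big\la e^{\min\{f(h(x)),B\}}\big\ra'-o(1).
\]

For admissible $\tilde\zeta$ near $\zeta$, define $\tilde V_\theta$ and $\tilde e$ from $\tilde\zeta$, and define a profile $\g$ by
\begin{equation}\label{eq:trial}
\g\big(\alpha\tilde V_\theta(t)/\tilde e\big):=\beta\sqrt{\tilde e}\,\tilde\zeta(t).
\end{equation}
Note that $\g\le2\beta$. By Lemmas~\ref{lem:cont} and~\ref{lem:rows}, the last expectation has the same limit as its analogue for the cascade of $\tilde\zeta\to\zeta$ with a field of covariance $\alpha\tilde V_\theta(\tau)$. That field is $\sqrt{\tilde e}$ times the cascade field of $\g/(\beta\sqrt{\tilde e})$. Without truncation, (F1) gives the value $c\beta\sqrt{\tilde e}\,MW_{\kappa,M}(c\g)$. Since $f\ge0$, truncation lowers it by at most $\E(e^{f(2Z)}-e^B)_+$, which vanishes as $B\to\infty$. Adding rows and columns in \eqref{eq:ass} gives
\begin{equation}\label{eq:sum}
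\frac{E_*}2+\frac{\log(6\beta)}\beta\ge\frac{\e\alpha}2\Big(1+\int_0^1\frac{dt}{1-\theta\bz}\Big)-\frac{\e e}2+\sqrt e\,\limsup_{\tilde\zeta\to\zeta}cW_{\kappa,M}(c\g).
\end{equation}

\emph{Recognizing $K_\e$.} Let $K^\alpha_\e$ be $K_\e$ with $\alpha$ in place of $\delta$. Put $Y(t)=1-\theta\int_t^1\tilde\zeta$ and $b=\alpha/\sqrt{\tilde e}$. Change variables to $v=\alpha\tilde V_\theta(t)/\tilde e$, so that $dv=(\alpha/\tilde e)Y^{-2}dt$. Since $Y'=\e\beta\tilde\zeta$, \eqref{eq:trial} gives
\[
b+\e\bg(v)=b+b\int_t^1\frac{Y'}{Y^2}=\frac b{Y(t)}>0,\qquad \alpha\int_0^1\frac{dv}{(b+\e\bg(v))^2}=1 .
\]
By \eqref{eq:bstat}, $b$ is the minimizer in $K^\alpha_\e(\g)$, and so
\[
\sqrt{\tilde e}\,K^\alpha_\e(\g)=\frac\alpha2\Big(1+\int_0^1\frac{dt}{Y(t)}\Big).
\]
The right side of \eqref{eq:sum} therefore equals $\sqrt e\,\limsup\{cW_{\kappa,M}(c\g)+\e K_\e^\alpha(\g)\}-\e e/2$.

The Lipschitz bound and $W_{\kappa,M}(0)\le1$ give $cW_{\kappa,M}(c\g)\ge W_{\kappa,M}(\g)-2/\beta$. As $M\to\infty$, $W_{\kappa,M}\to W$ uniformly on $\{\g\le2\beta\}$. So does $K^\alpha_\e\to K_\e$, because $K_\e$ is bounded there and $K^\alpha_\e/K_\e$ lies between $1$ and $\alpha/\delta$. By definition $W+\e K_\e\ge\e S_\e$. Hence
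\begin{equation}\label{eq:final}
\frac{E_*}2\ge\e\Big(\sqrt e\,S_\e-\frac e2\Big)-\eta ,
\end{equation}
where $\eta\ge\beta^{-1}\log(6\beta)$ tends to $0$ as $M\to\infty$ and then $\beta\to\infty$.

\emph{Conclusion.} For $\e=-$, maximizing over $e$ gives $-E_*\le\max\{S_-,0\}^2+2\eta$, and \eqref{eq:sub} finishes the proof.

For $\e=+$ we must locate $e$. Since $\kappa<sM$ and $d<\delta M$, Proposition~\ref{prop:bound} gives $e\le S_+^2$. Under $\la\cdot\ra'$, the mean of the exponent is at least its maximum minus $\log|\Sigma^{(q)}|$. Also $\E\la P_\omega\ra'=O(N^{2/3})$ by integration by parts. Hence $e\ge r^2:=E_*-2\eta\ge\alpha-2\eta>0$. The function $v\mapsto vS_+-v^2/2$ increases on $[0,S_+]$, so \eqref{eq:final} gives $rS_+-r^2/2\le r^2/2+2\eta$. Thus $S_+\le\sqrt{E_*}+2\eta/r$, and \eqref{eq:sub} again finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
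Since $s<\delta$, Lemma~\ref{lem:const} gives $S_->0$. By \eqref{eq:conc}, $\E\sigma_\e^2-(\E\sigma_\e)^2\to0$. Propositions~\ref{prop:bound} and~\ref{prop:sharp} then give $\E\sigma_\e\to S_\e$. Now apply \eqref{eq:conc} to $1+U=(N/n)\sigma_+^2$ and $1-L=(N/n)\sigma_-^2$.
\end{proof}

Note that $\E\sigma_+\to S_+$ has been proved for all $s\in(0,1)$, including $s\ge\delta$.

\subsection{Proof of Theorem \ref{thm:closed}}

Write $w=w(s)$. For any profile and any $t\in[0,1]$,
\begin{equation}\label{eq:Wlow}
W(\g)\ge w\sqrt t+\bg(t)/2 .
\end{equation}
To see this, put $t$ in the partition. The function $\sqrt N\|h\|_{(k)}$ dominates $\sqrt N\,h\cdot x$ for each $x\in T(k,N)$, and the steps of \eqref{eq:rec} on $[t,1]$ add $N\bg(t)/2$ to such a linear function. So at time $t$ the recursion is at least $\sqrt N\|h\|_{(k)}+N\bg(t)/2$. Jensen's inequality on $[0,t]$ and Lemma~\ref{lem:W} give \eqref{eq:Wlow}.

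The right side of \eqref{eq:Wlow} is concave in $t$ and is largest at some $t_*>0$. Put $m=w/\sqrt{t_*}$. The concave function $(mt+\bg(t))/2$ has the same one-sided derivatives at $t_*$, so it too is largest there. With \eqref{eq:Wlow} at $t_*$, this gives
\[
\bg(t)\le c+m(1-t)\quad\text{for all }t,\qquad c:=2W(\g)-m-w^2/m .
\]
Taking $t=1$ shows $c\ge0$. Shifting $b$ by $c$ in \eqref{eq:K} gives $\e K_\e(\g)\ge\e K_\e(m)-c/2$. By \eqref{eq:Km2}, for every $\sigma>0$,
\[
W(\g)+\e K_\e(\g)\ge\frac{w^2}{2m}+\frac m2+\e K_\e(m)\ge\e\sigma+\frac{w^2-\delta y(\sigma^2/\delta)}{2m}.
\]
Let $\sigma$ be the root of $\delta y(\sigma^2/\delta)=w^2$ with $\e(\sigma-\sqrt\delta)>0$. Then $\e S_\e\ge\e\sigma$. Together with $S_->0$, this proves the first assertions of the theorem and the left side of \eqref{eq:closed}.

For the right side, let $\lambda=S_\e^2/\delta$ and $m=\e(S_\e-\delta/S_\e)>0$. Use \eqref{eq:Wm} with $a=m+s/m$, and \eqref{eq:Km2}:
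\[
\e S_\e\le W(m)+\e K_\e(m)\le\e S_\e+\frac{2H(s)+s+s\log(1+m^2/s)-\delta y(\lambda)}{2m}.
\]
Since $m^2/s=(\lambda-1)^2/(\rho\lambda)$, this completes \eqref{eq:closed}.

Finally let $Y=y(\lambda)/\rho$. From below, $Y\ge w^2/s\ge z_s^2=(2+o(1))\log(1/s)$. There is an absolute constant $C$ such that $(\lambda-1)^2/\lambda\le Cy(\lambda)e^{y(\lambda)}$ for all $\lambda>0$. So \eqref{eq:closed} gives $(1-\rho)Y\le2\log(1/s)+3+\log(1+CY)$, and \eqref{eq:asym} follows. \qed

\subsection{Proof of Theorem \ref{thm:strict}}

We improve a given profile by adding a step near $t=1$, as Auffinger, Chen and Zeng \cite{ACZ} did for the Sherrington--Kirkpatrick model. Fix $\g$, with last value $m$, and take $a,\nu,\phi,x_0$ from Lemma~\ref{lem:W}. For $t_*$ inside the last interval of $\g$ and small $\eta>0$, let $\g_\eta=\g+\eta\mathbf 1_{[t_*,1)}$.

On the last interval the recursion is $f(t,x)=m^{-1}\log\E\exp(m\phi(x+\sqrt{1-t}\,Z))$. There the tilted chain extends to a Brownian motion $X_t$ with drift $m\,\partial_xf$, and $\partial_xf(t,X_t)=\E[\phi'(X_1)\mid X_t]$. The derivative of the step on $[t_*,1]$ in its exponent is $m^{-2}$ times the relative entropy of the tilted transition. By Girsanov's formula, or the It\^o isometry if $m=0$,
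\[
\frac{d}{d\eta}\cE_{\g_\eta}[\phi]\Big|_{\eta=0}=\frac12\int_{t_*}^1\E\big(\partial_xf(t,X_t)\big)^2dt=\frac12\int_{t_*}^1\Big(1-\E\operatorname{Var}(\phi'(X_1)\mid X_t)\Big)dt .
\]
Here we used $\E\phi'(X_1)^2=1$, which is \eqref{eq:stat}.

At $x_0>0$ the function $\phi'$ jumps from $0$ to $x_0/a$. The tilting densities are bounded below on compact sets, uniformly in $t$. So for $t$ near $1$, the event $|X_t-x_0|\le\sqrt{1-t}$ has probability at least a constant times $\sqrt{1-t}$. On this event, $X_1$ falls in each of $(0,x_0)$ and $(x_0,\infty)$ with conditional probability bounded below. Hence $\E\operatorname{Var}(\phi'(X_1)\mid X_t)\ge c\sqrt{1-t}$ for some $c>0$, and
\[
W(\g_\eta)-W(\g)\le\eta\Big(\frac{1-t_*}2-\frac c3(1-t_*)^{3/2}\Big)+o(\eta).
\]
Next let $b$ minimize $J_\e(\g,\cdot)$. Then
\[
\e K_\e(\g_\eta)-\e K_\e(\g)\le-\frac{\eta\delta}2\int_0^1\frac{1-\max\{t,t_*\}}{(b+\e\bg(t))^2}\,dt+o(\eta)\le\eta\Big(-\frac{1-t_*}2+C(1-t_*)^2\Big)+o(\eta).
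\]
For $\e=+$ the first inequality follows by keeping $b$ fixed. For $\e=-$ it follows because $J_-(\g_\eta,b)$ is jointly convex in $(\eta,b)$, and so lies above its tangent plane. The second inequality uses \eqref{eq:bstat}. Choose $t_*$ close to $1$ and then $\eta$ small. The sum of the two estimates is negative, so $\g$ is not optimal.

We turn to \cite{BCT}. The bounds there are $\mathcal L=1-\lambda^{min}(\delta,\rho)$ and $\mathcal U=\min_{\rho'\in[\rho,1]}\lambda^{max}(\delta,\rho')-1$. The numbers $\lambda^{min}\le1-\rho$ and $\lambda^{max}\ge1+\rho$ are the roots of $\delta\psi(\lambda)+H(s)=0$ for, respectively,
\begin{align*}
2\psi_{min}(\lambda)&=2H(\rho)+(1-\rho)\log\lambda+1-\rho+\rho\log\rho-\lambda,\\
2\psi_{max}(\lambda)&=\rho+\rho\log(\lambda/\rho)-y(\lambda).
\end{align*}
The function $\delta\psi+H(s)$ is nonpositive for $\lambda\le\lambda^{min}$ in the first case and for $\lambda\ge\lambda^{max}$ in the second. It suffices to show that it is positive at $\lambda=S_\e^2/\delta$.

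For $\e=+$ and $\rho\le1$, we have $\lambda>1$ and hence $1+(\lambda-1)^2/(\rho\lambda)<\lambda/\rho$. Positivity follows from \eqref{eq:closed}, whose proof for $\e=+$ also covers $\rho=1$. As $U^*$ is nondecreasing in $\rho$, applying this at the minimizing $\rho'$ gives $U^*<\mathcal U$.

For $\e=-$, put $d=\delta-s$ and $b=d/S_-$. A single support gives $S_-\le\sqrt\delta-\sqrt s$ by \cite{Silverstein}, so $b>\sqrt\delta$. Substitution gives
\[
2\delta\psi_{min}(S_-^2/\delta)=s\log(b^2/s)-\delta\log(b^2/\delta)+d-d^2/b^2 .
\]
Take $m=b-\delta/b$ and $a=mb^2/(b^2-s)$ in \eqref{eq:Wm} and \eqref{eq:Km}. The inequality $S_-\ge K_-(m)-W(m)$ then yields
\[
2\delta\psi_{min}(S_-^2/\delta)+2H(s)\ge m(b-a-2S_-)+d-\frac{d^2}{b^2}=\frac{ds\,(2b^2-\delta-s)}{b^2(b^2-s)}>0 .
\]
Hence $L^*<\mathcal L$. \qed

\section{Exact RIP Undersampling Theorems}\label{sec:under}

As in \cite{BCT}, StrongEquiv$(A,\ell^1)$ is the event that $\ell^1$-minimization recovers every $k$-sparse $x$ from $Ax$. The usual sufficient conditions of order $2k$ can be written as
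\begin{equation}\label{eq:cond}
\frac{1+U(2k,n,N;A)}{1-L(2k,n,N;A)}<c .
\end{equation}
Foucart and Lai \cite{FoLa} proved that $c=4\sqrt2-3$ suffices. Inserting $\mathcal L$ and $\mathcal U$ in their condition gives the curve $\rho_S^{FL}(\delta)$ of \cite{BCT}. Cai and Zhang \cite{CZ} proved that a symmetric RIP constant of order $2k$ below $1/\sqrt2$ suffices. After rescaling $A$, this is \eqref{eq:cond} with $c=3+2\sqrt2$, and no larger $c$ works for all matrices \cite{DG}.

\subsection{Region of StrongEquiv$(A,\ell^1)$ Certified by the RIP}

Upper bounds on $L$ and $U$ can show only where \eqref{eq:cond} holds. The limits also show where it fails.

\begin{definition}[RIP Phase Transition]
For $c>1$, let
\[
\mu(\delta,\rho):=\frac{1+U^*(\delta,2\rho)}{1-L^*(\delta,2\rho)},\qquad \rho^*(\delta;c):=\sup\{\rho\in(0,1/2):\mu(\delta,\rho)<c\},
\]
and put $y_c:=y\big(\log c/(c-1)\big)$.
\end{definition}

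\begin{theorem}\label{thm:pt}
Let $A$ be Gaussian and let $(k,n,N)$ grow proportionally with $\rho<1/2$. The probability of \eqref{eq:cond} tends to $1$ if $\rho<\rho^*(\delta;c)$ and to $0$ if $\rho>\rho^*(\delta;c)$, exponentially in $n$. Moreover:
\begin{itemize}
\item[(i)] $\rho^*(\delta;4\sqrt2-3)>\rho_S^{FL}(\delta)$ for every $\delta\in(0,1)$;
\item[(ii)] $w(2\rho)^2<y_c$ whenever $\rho<\rho^*(\delta;c)$;
\item[(iii)] $\rho^*(\delta;c)\sim y_c/(4\log(1/\delta))$ as $\delta\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $\delta$. By \eqref{eq:W} and \eqref{eq:S}, $S_+$ is an infimum and $S_-$ a supremum of affine functions of $s$. So $S_+$ is concave, $S_-$ is convex, and $\mu$ is continuous in $\rho$. As limits of $\sigma_\pm$, $S_+$ is nondecreasing on $(0,1)$ and $S_-$ is nonincreasing on $(0,\delta)$.

We have $S_+\le\sqrt\delta+w(s)<\sqrt\delta+1$. Keeping the $k$ largest entries of a top singular vector of $G$ gives $S_+\ge(1-\sqrt{1-s})(\sqrt\delta+1)$, which tends to $\sqrt\delta+1$ as $s\to1$. A concave nondecreasing function that does not attain its supremum is strictly increasing. So $\mu$ is strictly increasing in $\rho$, and it tends to $1$ as $\rho\to0$ by \eqref{eq:asym}. The first assertion now follows from Theorem~\ref{thm:main}. Part (i) follows from Theorem~\ref{thm:strict} and continuity.

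The ratio of the two roots of $y(\lambda)=v$ is continuous and strictly increasing in $v$, and equals $c$ at $v=y_c$. If $\mu<c$, then \eqref{eq:closed} gives $w(2\rho\delta)^2/\delta<y_c$. The function $w(s)^2=\int_0^sz_v^2\,dv$ is concave and vanishes at $0$, so $w(2\rho\delta)^2/\delta\ge w(2\rho)^2$. This proves (ii). For (iii), take $\rho=t/\log(1/\delta)$ with $t>0$ fixed. By \eqref{eq:asym}, both $y(1+U^*(\delta,2\rho))$ and $y(1-L^*(\delta,2\rho))$ tend to $4t$. So for small $\delta$, $\mu<c$ if $4t<y_c$ and $\mu>c$ if $4t>y_c$.
\end{proof}

\subsection{Comparison with the Polytope Analysis}

In \cite{BCT} the RIP guarantee needs at least $317k$ measurements, whereas the polytope guarantee can need as few as about $5.9k$. Theorem~\ref{thm:pt} shows that part of this gap cannot be removed by better estimates. For the optimal constant $c=3+2\sqrt2$ we have $y_c=0.3727\ldots$, while $w(0.08)^2>0.38$. By (ii), the RIP condition of order $2k$ fails for Gaussian matrices whenever $\rho>1/25$, whatever the value of $\delta$.

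Under strong undersampling the comparison becomes exact. By (iii), the condition starts to hold at
\[
n\sim\frac4{y_c}\,k\log\frac Nn=10.73\ldots\,k\log\frac Nn .
\]
The corresponding polytope guarantee of Donoho and Tanner \cite{DT} is $n\sim2e\,k\log(N/n)$. The ratio of the two is $2/(e\,y_c)=1.97\ldots$.

\subsection{Further Considerations}

Theorem~\ref{thm:main} can be inserted in any guarantee that depends continuously on finitely many RIP constants, including those for noisy measurements and for greedy algorithms. The numbers just quoted concern order $2k$ only; the conditions of other orders in \cite{CZ} have their own transitions.

We have not solved \eqref{eq:S} numerically. By Theorem~\ref{thm:strict} no finite number of steps is optimal, and we do not know how fast the $r$-step bounds converge. The proof also relies on the rotation invariance of $G$, so it does not cover other matrix ensembles.

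\end{document}
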